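\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathbf V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Normal boundary control with one Fourier mode]
{Null Controllability of the Navier--Stokes Equations in a 2-D Channel
Using One Fourier Mode of the Normal Boundary Velocity}
\author{Claude}
\date{Autonomous unpublished manuscript}

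\begin{document}

\begin{abstract}
We study the incompressible Navier--Stokes equations in a periodic
two-dimensional channel. The tangential velocity is zero on both walls, one
wall is impermeable, and the normal velocity on the other wall is
$a_1(t)\cos(2\pi x/L)+a_2(t)\sin(2\pi x/L)$. We prove that two smooth scalar
inputs $a_1,a_2$ bring every initial state of finite energy exactly to rest in
any positive time. The effect is nonlinear: for the Stokes system no finite
number of inputs is enough, even for data of zero average.
\end{abstract}

\maketitle

\section{Introduction}

Let a viscous incompressible fluid fill the channel
$\Omega=(\R/L\Z)\times(0,1)$. Its velocity $U=(u,v)$ and its pressure $p$,
both $L$-periodic in $x$, satisfy
\begin{equation}\label{NS}
\begin{gathered}
\partial_tU+(U\cdot\nabla)U-\nu\Delta U=\nabla p,\qquad
\operatorname{div}U=0\qquad\text{in }\Omega\times(0,T),\\
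U(x,0,t)=(0,0),\qquad U(x,1,t)=(0,\psi(x,t)),\qquad U(\cdot,0)=U_0 .
\end{gathered}
\end{equation}
Here $\nu,L>0$ are arbitrary, and the control $\psi$ has mean zero in $x$.
We put $\kappa=2\pi/L$.

\begin{definition}
Let $\mathcal Z$ be a space of functions of $x$. A state $U_0$ is
\emph{null controllable at time $T$ with profiles in $\mathcal Z$} if
$U(T)=0$ for some $\psi\in L^2(0,T;\mathcal Z)$.
\end{definition}

Chowdhury, Mitra and Renardy \cite{CMR} considered the linearization of
\eqref{NS} at rest. They showed that every $U_0$ with $\int_0^LU_0\,dx=0$ is
null controllable at any time when $\mathcal Z$ consists of all $L^2$
functions of mean zero, and they left the nonlinear problem open. We treat
the nonlinear system, with no condition on the size or the average of $U_0$,
and with the two-dimensional space of profiles
\begin{equation}\label{two}
\psi(x,t)=a_1(t)\cos\kappa x+a_2(t)\sin\kappa x .
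\end{equation}
The main result (Theorem \ref{main} in Section \ref{sec3}) says that
\emph{every state of finite energy is null controllable at every time $T>0$
by a control \eqref{two} with $a_1,a_2\in C_c^\infty(0,T)$.}

Linearization at rest cannot give this. For the Stokes system, \eqref{two}
acts only on the wave numbers $\pm\kappa$. Moreover, no other
finite-dimensional $\mathcal Z$ gives null controllability, because the
reciprocals of the eigenvalues are not summable (Proposition \ref{stokes}).
The wave number $j\kappa$ is reached only at order $j$ in the control, so all
orders of the nonlinearity have to be used, with bounds that are explicit
in $j$.

The key estimate is Proposition \ref{key}. Using about $\log K$ separated time
frequencies, we reach all wave numbers up to $K\kappa$ with coefficients at
least $\exp(-K\log^6K)$. This loss is far smaller than the viscous damping
$\exp(-cK^2t)$ of the remaining modes. We use these coefficients along a
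trajectory that leaves rest, follows a periodic orbit and returns to rest, all
up to negligible errors. A separate argument makes large data small.

For \eqref{NS} with an unrestricted normal control, Chowdhury and Ervedoza
\cite{CE} obtained local stabilization at any exponential rate, by acting on
the mean flow at second order. In smooth bounded domains, J.-L.~Lions' problem
of small-time global controllability with no-slip walls was recently solved by
Huang, Liu and Zhuo \cite{HLZ} and by Liao, L\"u, Wang and Zhang \cite{LLWZ}.
The result closest to ours is in \cite{LLWZ}: global exact controllability to
trajectories by a normal velocity supported in any open part of the boundary.
Another proof is given in \cite{HLZZ}. The controls in \cite{HLZ,HLZZ,LLWZ}
range over infinite-dimensional spaces of profiles. Our control is not
localized, but it consists of two functions of time.

Finitely many inputs have mostly been studied for distributed forces. The
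method of Agrachev and Sarychev \cite{AS} gives approximate controllability
and exact controllability of finite-dimensional projections; see Shirikyan
\cite{Sh}, and Buffe, Duca and Parada \cite{BDP} for approximate
controllability by localized forces on the torus. Beauchard and Marbach
\cite{BM} constructed a scalar-input parabolic equation in which a quadratic
term recovers infinitely many lost directions. We know of no earlier exact
null controllability theorem for the Navier--Stokes equations with finitely
many boundary inputs.

Several tools are borrowed. The local argument combines Coron's return method
\cite{Cor}, a time iteration as in Lebeau and Robbiano \cite{LR}, and
exponentially accurate averaging in the spirit of Neishtadt \cite{Nei}. The
global argument enlarges the set of controls step by step as in \cite{AS},
using the steady streaming of Rayleigh \cite{Ray} and Longuet-Higgins
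\cite{LH}. The use of streaming to prescribe a slip velocity, its splitting
into pieces small enough for Hardy's inequality, and the low-frequency
correction of the energy appear in \cite{LLWZ}. The Stokes drift is used as a
control in \cite{HLZ}.

Section \ref{sec2} contains the function spaces, the spectrum of the Stokes
operator and the key estimate. In Section \ref{sec3} we state the theorem,
reduce it to two propositions, and prove them.

\section{Spectral analysis and interaction of modes}\label{sec2}

By a scaling and the reflection $y\mapsto1-y$, we assume from now on that
$\nu=1$ and that \emph{the control acts on the wall $y=0$}. We write
$U=\nabla^\perp\Psi=(\Psi_y,-\Psi_x)$ and $d=\min(y,1-y)$. A control
\eqref{two} then amounts to
\[
\Psi(x,0,t)=f(t)e^{i\kappa x}+\bar f(t)e^{-i\kappa x}
\]
with one complex function $f$. Positive constants $c,C$ may change from line
to line.

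\subsection{Functional framework}
Let $\V^0$ be the space of divergence-free fields in $L^2(\Omega)^2$ with zero
normal trace, with norm $\|\cdot\|_2$, and let $\V^1=\V^0\cap H^1_0(\Omega)^2$.
Let $A$ be the positive Stokes operator, $S(t)=e^{-tA}$, and $X=D(A^{3/4})$
with the norm $\|U\|=\|A^{3/4}U\|_2$. The same letters denote the
complexifications. A field has \emph{mode $j$} if it depends on $x$ through
$e^{ij\kappa x}$.

For $U_0\in\V^0$ and smooth boundary data that vanish near $t=0$, there is a
unique global weak solution, and it is smooth for $t>0$. At positive times the
uncontrolled flow maps weakly convergent sequences of $\V^0$ to convergent
sequences of $X$. These are standard facts in dimension two \cite{Tem}.

Fix smooth divergence-free liftings $\Theta^\pm$, of modes $\pm1$, of the
boundary data above. Replace $\bar f$ by an independent function $\tilde f$,
and put $V=U-f\Theta^+-\tilde f\Theta^-$.

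\begin{lemma}\label{flow}
On a small ball of $X\times C_b^1\times C_b^1$, the map
$(V(0),f,\tilde f)\mapsto V\in C_b([0,\infty);X)$ is holomorphic and is bounded
by $C$ times the norm of the data. The same holds for the small bounded
solution on $\R$, as a function of $(f,\tilde f)$. If $f=\tilde f=0$, then $V$
extends holomorphically to $|\arg t|<\pi/4$ with the same bound.
\end{lemma}

\begin{proof}
Since $X\subset H^1\cap L^\infty$, the nonlinear term is a bounded bilinear
map into $L^2$. Also $\|S(t)\|_{\V^0\to X}\le C|t|^{-3/4}e^{-c|t|}$ for
$|\arg t|<\pi/4$. Apply the contraction principle to Duhamel's formula.
\end{proof}

\subsection{The linearized system and its modes}
Let $\lambda_{j,1}<\lambda_{j,2}<\cdots$ be the eigenvalues of $A$ in mode $j$,
and let $\Phi_{j,l}$ be eigenfunctions normalized in $L^2$. In mode $0$ we have
$\lambda_{0,l}=l^2\pi^2$, and $\Phi_{0,l}$ is a multiple of $(\sin l\pi y,0)$.
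The next lemma is essentially contained in \cite{CMR}.

\begin{lemma}\label{eig}
Let $j\ge1$ and $k=j\kappa$. Put $n_l=k\tanh(k/2)$ for odd $l$ and
$n_l=k\coth(k/2)$ for even $l$. The eigenvalues are simple, and
$\lambda_{j,l}=k^2+m_l^2$ with $l\pi<m_l<(l+1)\pi$ and $m_{l+1}-m_l\ge c$.
The field $\Phi_{j,l}$ is a multiple of $\nabla^\perp(\varphi e^{ikx})$, where
\[
\varphi''(0)=-\lambda_{j,l},\qquad \varphi'''(0)=n_l\lambda_{j,l},\qquad
\|\varphi\|_{C^3}\le C(j+l)^4 .
\]
\end{lemma}

\begin{proof}
With $\Delta_k=\partial_y^2-k^2$, the problem is
$\Delta_k^2\varphi=-\lambda\Delta_k\varphi$ with $\varphi=\varphi'=0$ at both
ends, and $\lambda=k^2+m^2$ with $m>0$. Even and odd solutions about $y=1/2$
exist when $m\tan\frac m2=-k\tanh\frac k2$ and $m\cot\frac m2=k\coth\frac k2$,
respectively. This gives one root in each interval $(l\pi,(l+1)\pi)$, $l\ge1$,
and
\[
m_l+2\arctan\frac{n_l}{m_l}=(l+1)\pi,\qquad
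\varphi=\cos m_ly-\frac{n_l}{m_l}\sin m_ly-\cosh ky+\frac{n_l}{k}\sinh ky .
\]
The hyperbolic part is bounded by $1$. The gap follows because
$n_{l+1}/m_{l+1}\le\coth^2(\kappa/2)\,n_l/m_l$.
\end{proof}

\begin{proposition}\label{stokes}
For the Stokes system, for every $T>0$ and every finite-dimensional space
$\mathcal Z\subset L^2$, some state of zero average in $x$ is not null
controllable at time $T$ with profiles in $\mathcal Z$.
\end{proposition}

\begin{proof}
Suppose the contrary, complexify, and enumerate the eigenpairs with $j\ge1$ as
$(\lambda_n,\Phi_n)$. Let $\psi_n$ steer $\Phi_n$ to zero, and put
$Z_n(z)=\int_0^Te^{-z(T-t)}\psi_n(t)\,dt$. Testing the equation with $\Phi_m$
gives linear forms $\Lambda_m$ on $\mathcal Z$ with
$\Lambda_mZ_n(\lambda_m)=\delta_{mn}$. In particular, each eigenvalue is
repeated at most $\dim\mathcal Z$ times.

Let $p=\max_z\dim\operatorname{span}_nZ_n(z)$. Choose $p$ of the $Z_n$ having a
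$p\times p$ minor $D\not\equiv0$. If $m$ is not one of the chosen indices, then
$Z_m(\lambda_m)$ is not in the span of the chosen vectors, so $D(\lambda_m)=0$.
But $D$ is holomorphic and bounded for $\re z>0$, and $\sum1/\lambda_m=\infty$
by Lemma \ref{eig}. This contradicts the Blaschke condition.
\end{proof}

We now write the nonlinear term in modes. The vorticity $w=\Delta\Psi$
satisfies
\[
(\partial_t-\Delta)w=-(\partial_y^2-\partial_x^2)(uv)
-\partial_x\partial_y(u^2-v^2).
\]
Hence a component $\Psi^{\rm out}(y,t)e^{ik'x}$ with $k'\ne0$ solves
\begin{equation}\label{mode}
(\partial_t-\Delta_{k'})\Delta_{k'}\Psi^{\rm out}=G'' ,
\end{equation}
where primes denote $y$-derivatives. Each unordered pair of components
$\Psi e^{ikx}$, $\tilde\Psi e^{i\tilde kx}$ with $k+\tilde k=k'$ contributes to
$G$ the term
\begin{equation}\label{G}
G(\Psi,\tilde\Psi)=i(1+k'^2I^2)(\tilde k\Psi'\tilde\Psi+k\Psi\tilde\Psi')
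-2ik'I(\Psi'\tilde\Psi'+k\tilde k\Psi\tilde\Psi),\qquad I=\int_{1/2}^y .
\end{equation}
A component paired with itself contributes half of this. For $k'=0$ the mean
flow satisfies $\partial_tu-u''=G'$. If both components are harmonic, then
$G(\Psi,\tilde\Psi)$ is affine, and it is constant when $k'=0$.

Let $\varphi$ be as in Lemma \ref{eig}, and let $\Psi$ be the component of
mode $j$. Integration by parts in \eqref{mode} gives
\begin{equation}\label{moment}
\Big(\frac d{dt}+\lambda_{j,l}\Big)\int_0^1\Psi\,\Delta_k\varphi\,dy
=\Psi(0,t)\varphi'''(0)+\int_0^1G\varphi''\,dy .
\end{equation}
Affine parts of $G$ do not contribute to \eqref{mode} or \eqref{moment}, and we
discard them.

\subsection{Oscillating controls and the modes they reach}\label{osc}
Let $K$ be a large integer. We write $a\lesssim b$ for $a\le K^Cb$, with $C$
depending only on $L$. Set
\[
\tau=K^{-7},\quad N=K^4,\quad \varpi=K^{13},\quad
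r=\lfloor\log_2K\rfloor,\quad \varrho=e^{\log^4K},\quad
\theta_n=\varrho^{\,r+1-n}.
\]
For $0\le n\le r$ choose $\omega_n\in(2^n+N\Z)\varpi$ with
\[
|\omega_0-\theta_0^4|\le N\varpi,\qquad
|\omega_n-\theta_n^2|\le N\varpi\quad(n\ge1),
\]
and put $\mu_n=\sqrt{\omega_n}$. Note that $\log\omega_0\le C\log^5K$ and
$K^{Cr^2}=\varrho^{o(1)}$. We call $\sigma$ \emph{near $\pm\omega_n$} if
$|\sigma\mp\omega_n|\lesssim\omega_n\varrho^{-2}$. We write integers in base
two as $q=\sum_{n\in D(q)}2^n$, and put $q_-=\min D(q)$ and $q_+=\max D(q)$.

Define
\[
F_r=e^{i\omega_rt},\qquad F_n=e^{i\omega_nt}+e^{-i\omega_nt}F_{n+1},\qquad
\sigma_0=\omega_0,\qquad \sigma_j=-\!\!\sum_{n\in D(j-1)}\!\!\omega_n
\]
for $0\le n<r$ and $1\le j\le K$. The frequencies of $F_0$ are
$\omega_m-\omega_0-\dots-\omega_{m-1}$, $0\le m\le r$. Modulo $N\varpi$ they
all equal $\varpi$, while $\sigma_j\equiv(1-j)\varpi$.

Fix a real $\vartheta\in C_c^\infty(\frac14,\frac34)$ equal to $1$ on
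$[\frac13,\frac23]$. Put $\chi_0(t)=\exp(-K^{18}(t-\tau/2)^2)$ and
$\chi(t)=\vartheta(t/\tau)\chi_0(t)$. We use the controls
\begin{equation}\label{burst}
f(t)=\chi(t)F(t+\phi),\qquad
F(t)=\alpha F_0(t)+\sum_{j=0}^Ks_je^{i\sigma_jt},
\end{equation}
where $\alpha,s_0$ are real and $s_1,\dots,s_K$ are complex. Put
$s_{-j}=\bar s_j$ and $z=(\alpha,s)$, and let $|z|$ be the sum of the moduli of
the entries.

Let $\cP_\phi(U,z)$ be the state at time $\tau$ that starts from $U$, and let
$\cG(U,z)$ be its average over a period $2\pi/\varpi$ of $\phi$. Regard
$\alpha$ and $s_{-K},\dots,s_K$ as independent complex variables. By Lemma
\ref{flow}, both maps are holomorphic and bounded by $C$ for $\|U\|<c$,
$|z|<\omega_0^{-2}$.

Let $E_j$ be the Taylor coefficient of $\alpha^{p_j}s_j$ in $\cG(0,z)$, where
$p_0=1$ and $p_j=j-1$ for $j\ge1$.

\begin{proposition}\label{key}
For large $K$, for $0\le j\le K$ and for $1\le l\le K$,
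\[
|\langle E_j,\Phi_{j,l}\rangle|\ge\exp(-K\log^6K).
\]
\end{proposition}

The coefficient $E_j$ is a sum over the ways of combining $j$ waves two at a
time. We shall show that one way dominates. For functions of $y$ put
\begin{gather*}
|G|_*=\sup\,(d+\omega_0^{-1})|G|,\\
[\Psi]_0=\|\Psi\|_\infty+|\Psi'|_*,\qquad
[\Psi]_1=\|\Psi\|_\infty+\|\Psi'\|_\infty+|\Psi''|_* .
\end{gather*}
Then $\|G\|_{L^1}\lesssim|G|_*$. All wave numbers below are at most $\kappa K$.
Let $h_k(y)=\sinh(k(1-y))/\sinh k$. Formula \eqref{G} gives directly
\begin{equation}\label{bil}
|G(\Psi,\tilde\Psi)|_*\lesssim[\Psi]_0[\tilde\Psi]_0,\qquad
|G(\Psi,h_\kappa)'|_*\lesssim[\Psi]_1 .
\end{equation}

Let $k\ge\kappa$, $\varrho^2/4\le|\sigma|\lesssim\omega_0$ and
$\mu=\sqrt{k^2+i\sigma}$. At time frequency $\sigma$, equation \eqref{mode}
reads
\begin{equation}\label{res}
(\mu^2-\partial_y^2)(\partial_y^2-k^2)\Psi=G'' .
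\end{equation}
The homogeneous solution $\ell=\ell_{k,\sigma}=h_\mu-h_k$ vanishes at both
ends. It satisfies $\ell'(0)=-\mu+O(K)$, $\ell'(1)=O(K)$, $[\ell]_0\lesssim1$
and $[\ell]_1\lesssim|\mu|$. The homogeneous solution with $k=\kappa$,
$\Psi(0)=1$ and $\Psi'(0)=\Psi(1)=\Psi'(1)=0$ is therefore
\begin{equation}\label{prim}
e_\sigma=h_\kappa+\epsilon_0\ell(y)+\epsilon_1\ell(1-y),\qquad
\epsilon_0=\frac{h_\kappa'(0)}{\mu}+O(|\mu|^{-2}),\quad
\epsilon_1=O(|\mu|^{-1}).
\end{equation}

We call $G$ a \emph{layer of level $n$ and strength $\gamma$} if, up to an
affine function, $G=G^1+G^2$ with
\[
\int_0^1G^1=\gamma,\qquad |G^1|\lesssim|\gamma|\mu_ne^{-\mu_ny/2},\qquad
|G^2|_*\lesssim|\gamma|/\varrho .
\]

\begin{lemma}\label{resolvent}
The solution of \eqref{res} with $\Psi=\Psi'=0$ at both ends satisfies
\begin{equation}\label{resest}
|\mu|[\Psi]_0+[\Psi]_1\lesssim\min\{|G|_*,\ |\mu|^{-1}|G'|_*\}.
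\end{equation}
If $G$ is a layer of level $n$ and strength $\gamma$, and if
$|\mu|\lesssim\mu_n/\varrho$, then
$[\Psi-\gamma\ell/\mu]_0\lesssim|\gamma/\mu|/\varrho$.
\end{lemma}

\begin{proof}
A fundamental solution is
$\cK=(i\sigma)^{-1}\big(\frac{e^{-\mu|y|}}{2\mu}-\frac{e^{-k|y|}}{2k}\big)$.
Apart from the term $-\delta_0$ in $\cK^{(4)}$, we have
\[
|\cK^{(m)}|\lesssim|\mu|^{m-3}e^{-|\mu y|/2}+|\mu|^{-2}\qquad(m\le4).
\]
Convolution with $|\mu|e^{-|\mu y|/2}$ has norm at most $C\log\omega_0$ for
$|\cdot|_*$. To see this, split the integral according to whether the weight
at the integration point is at least half the weight at $y$.

Extend $G$ and $G'$ by zero. The particular solutions $\Psi_0=\cK''*G$ and
$\Psi_0=\cK'*G'$ then satisfy the first and the second bound in
\eqref{resest}, respectively. We remove their boundary values by adding
multiples of $h_k$, $\ell$ and their reflections. The coefficients are
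$\lesssim\|\Psi_0\|_\infty+|\mu|^{-1}\|\Psi_0'\|_\infty$, which gives
\eqref{resest}.

For the last claim, $G^2$ is covered by \eqref{resest}. Take $\gamma=1$ and
$\Psi_0=\cK''*G^1$. Compare the kernel at $y-y'$ with the kernel at $y$, using
the mean value theorem for $y'<y$ and the decay of $G^1$ for $y'>y$. This gives
\[
\Big[\Psi_0-\frac{e^{-\mu y}}{2\mu}\Big]_0\lesssim\mu_n^{-1}+|\mu|^{-2}.
\]
Also $|\Psi_0'(0)-\frac12|+|\Psi_0'(1)|\lesssim1/\varrho$, since
$\cK'''(0^-)=\frac12$. Within the stated error the boundary correction is thus
$(\ell-h_k)/2\mu$, and the sum is $\ell/\mu$.
\end{proof}

\begin{lemma}\label{pairs}
Let $\sigma$ be near $\omega_n$, let $\tilde\sigma$ be near $-\omega_n$, and let
$k,\tilde k\ge\kappa$. Then
$G(\ell_{k,\sigma},\ell_{\tilde k,\tilde\sigma})$,
$G(\ell_{k,\sigma},e_{\tilde\sigma})$ and $G(e_\sigma,e_{\tilde\sigma})$ are
layers of level $n$, with the respective strengths
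\[
\tfrac{3i}2(k+\tilde k)+\tfrac12(\tilde k-k),\qquad -i\kappa,\qquad
-i\sqrt2\,\kappa h_\kappa'(0)/\mu_n .
\]
If $e_{\tilde\sigma}$ carries the wave number $-\kappa$, the last strength is
$\sqrt2\,\kappa h_\kappa'(0)/\mu_n$, and the affine part is constant.
\end{lemma}

\begin{proof}
Discard the pairs of harmonic terms. In the first two cases each remaining
term contains $e^{-\mu y}$ or $e^{-\tilde\mu y}$, up to exponentially small
errors. With a relative error $\lesssim1/\varrho$ we may put
$\mu=\mu_ne^{i\pi/4}$ and $\tilde\mu=\bar\mu$, replace the harmonic factors by
their value $1$ at $y=0$, and keep only the terms of size $\mu_n$. These are
\[
i(\tilde k\Psi'\tilde\Psi+k\Psi\tilde\Psi')
+2i(k+\tilde k)\int_y^\infty\Psi'\tilde\Psi' .
\]
For $\Psi=e^{-\mu y}-1$ and $\tilde\Psi=\bar\Psi$, the integrals of
$\Psi'\tilde\Psi$, $\Psi\tilde\Psi'$ and $y\Psi'\tilde\Psi'$ over $(0,\infty)$
are $\frac{1-i}2$, $\frac{1+i}2$ and $\frac12$. This gives the first strength.
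For $\tilde\Psi=1$ we get $-i\tilde k$, which gives the second.

In the remaining cases insert \eqref{prim}. Products of two layer terms are
$\lesssim\mu_n^{-2}$ in $|\cdot|_*$. So is the interaction of $h_\kappa$ with
the layer at $y=1$, because $h_\kappa(1)=0$. What is left has strength
$-i\tilde k\epsilon_0-i\kappa\tilde\epsilon_0$ with $\tilde k=\pm\kappa$.
\end{proof}

For the rest of this section we replace $\chi$ by the function obtained from
$\chi_0$ by restricting its Fourier transform to $|\sigma|\le K^{11}$, and we
use the bounded solution on $\R$. The change is at most $e^{-cK^4}$ in
$C_b^1$. By Lemma \ref{flow} and Cauchy's estimates, $E_j$ changes by at most
$(C\omega_0^2)^Ke^{-cK^4}$, which is negligible.

For $\Psi=\int e^{i\sigma t}\widehat\Psi(\sigma)\,d\sigma$, the norms above
are applied to $\widehat\Psi(\sigma)$ and then integrated in $\sigma$. The
bounds \eqref{bil} persist, and $\int|\widehat\chi|\le1$. The shift $\phi$
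only multiplies the terms of $F$ by numbers of modulus one, so all estimates
are uniform in $\phi$. We omit it from the notation.

Let $\Psi_qe^{iq\kappa x}$, $1\le q\le K$, be the part of mode $q$ in the
coefficient of $\alpha^q$ of the stream function. It involves only $f$, not
$\bar f$. Thus $\widehat\Psi_1=\widehat{\chi F_0}\,e_\sigma$. For $q\ge2$,
$\Psi_q$ solves \eqref{mode} with zero boundary data and
$G=\frac12\sum_{p+p'=q}G(\Psi_p,\Psi_{p'})$.

Every frequency of $\Psi_q$ has the form $\sum a_n\omega_n+O(K^{12})$, with
integers $|a_n|\le K$ such that $\sum a_n2^n=q$. Some $a_n$ with $n\le q_-$ is
nonzero. Therefore
\begin{equation}\label{freq}
|\sigma|\ge\tfrac12\omega_{q_-}\quad\text{on the spectrum of }\Psi_q .
\end{equation}
Put $M_1=1/\theta_0$ and $M_q=(\mu_{q_-}[\Psi_q]_0+[\Psi_q]_1)/\theta_{q_-}$
for $q\ge2$. Put also
\begin{gather*}
c_0=1,\qquad c_1=-i\sqrt2\,\kappa h_\kappa'(0)/\mu_0,\qquad
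c_{n+1}=3i\kappa2^nc_n^2/\omega_n\quad(n\ge1),\\
\eta_n=|c_n|/\theta_n^2,\qquad \eta(q)=\prod_{n\in D(q)}\eta_n,\qquad
W_q=\theta_{q_+}\eta(q).
\end{gather*}
Then $\eta_n^2\le C\varrho^{-2}\eta_{n+1}$ for $0\le n<r$. If the binary
addition $p+p'=q$ has $m$ carries, it follows that
\begin{equation}\label{carry}
\eta(p)\eta(p')\le(C\varrho^{-2})^m\eta(q),\qquad
q_--p'_+\le q_--p'_-\le m .
\end{equation}
The last inequality holds because a carry occurs at each position from $p'_-$
to $q_--1$.

\begin{lemma}\label{tree}
For $q\le K$ we have $M_q\le K^{Cr}W_q$. For $1\le n\le r$ we have
\[
[\Psi_{2^n}-\Psi_{2^n}^*]_0\le K^{Cr}\varrho^{-1/2}W_{2^n},
\qquad\text{where}\quad
\widehat{\Psi^*_{2^n}}=c_n\,\widehat{\chi^{2^n}F_n}\;
\frac{\ell_{2^n\kappa,\sigma}}{\mu}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1.} We claim that a pair $p+p'=q$ contributes
\begin{equation}\label{rec}
\lesssim M_pM_{p'}\quad\text{to}\quad\theta_{q_-}M_q .
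\end{equation}
For $p,p'\ge2$ this follows from \eqref{bil}, \eqref{resest} and \eqref{freq}.

If $p'=1$, split $\Psi_1$ by \eqref{prim}. The layer part has
$[\,\cdot\,]_0\lesssim\mu_0^{-1}\lesssim M_1^2$ and is treated in the same
way. For the part $h_\kappa$ there are three cases. If $p\ge3$ is odd, it
contributes $\lesssim[\Psi_p]_0\le\theta_0M_p/\mu_0\lesssim M_1M_p$. If $p$ is
even, then $q$ is odd, and the second bounds in \eqref{bil} and \eqref{resest}
give $\lesssim[\Psi_p]_1/\mu_0\lesssim M_1M_p$. If $p=1$, the pair
$(h_\kappa,h_\kappa)$ drops out and the rest is $\lesssim M_1^2$.

\emph{Step 2.} Let $p\ge p'$, with $m$ carries in $p+p'=q$. By \eqref{carry},
\[
\frac{W_pW_{p'}}{\theta_{q_-}W_q}
\le C^m\varrho^{-2m+(q_+-p_+)+(q_--p'_+)} .
\]
If $m=0$, then $q_+=p_+$ and the exponent is at most $0$. If $m\ge1$, the
exponent is at most $-1$, unless $m=1$, $q_+=p_++1$ and $q_-=p'_++1$. In that
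case the single carry is at the position $p_-=p'_-=p'_+=p_+$, so $p=p'$ is a
power of two.

\emph{Step 3.} Let $B=K^{C_1}$ with $C_1$ large. We prove by induction on $q$
that
\[
M_q\le B^{2|D(q)|-1}W_q,\qquad
[\Psi_{2^n}-\Psi^*_{2^n}]_0\le B^n\varrho^{-1/2}W_{2^n}.
\]
For $q=1$ we have $M_1=W_1$. By Steps 1 and 2, the pairs without carries
contribute $\lesssim B^{2|D(q)|-2}W_q$ to $M_q$. The pairs with carries, other
than $(2^n,2^n)$, contribute at most $\varrho^{-1+o(1)}W_q$. This settles the
case where $q$ is not a power of two.

Let $q=2^{n+1}$. Every pair has a carry, so only $(2^n,2^n)$ remains. Suppose
$n\ge1$. The second induction hypothesis gives $[\Psi_{2^n}]_0\lesssim W_{2^n}$
with a constant independent of $C_1$. Hence this pair contributes
$\lesssim W_q$ to $M_q$, which proves the first bound.

Replacing $\Psi_{2^n}$ by $\Psi^*_{2^n}$ changes $\Psi_q$ by
$\lesssim B^n\varrho^{-1/2}W_q$ in $[\,\cdot\,]_0$. Now
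\[
\tfrac12F_n^2=F_{n+1}+\tfrac12e^{2i\omega_nt}
+\tfrac12e^{-2i\omega_nt}F_{n+1}^2 .
\]
For the last two terms $|\mu|\ge\mu_n$, so they contribute
$\lesssim W_q/\varrho$ in $[\,\cdot\,]_0$. By Lemmas \ref{resolvent} and
\ref{pairs}, the first term gives $\Psi^*_q$ with an error
$\lesssim W_q/\varrho$. For $n=0$ the argument is the same, using \eqref{rec}
and the third strength in Lemma \ref{pairs}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $j\ge2$ and $J=j-1$. For $0\le R\le J$, let $Y_R$ be the part of mode
$j-R$ in the coefficient of $\alpha^{J-R}s_j$. Then $Y_J$ is built from the
$e_\sigma$ with $\sigma$ near $-\omega_{J_-}$. For $R<J$, the source of $Y_R$
is $\sum_{p\ge1}G(\Psi_p,Y_{R+p})$.

The source of $Y_0$ is thus a sum over paths $J=R_0>R_1>\dots>0$. As in
\eqref{freq}, with $\sum a_n2^n=-R$, the term of any path at a stage $R\ge1$
has frequencies $|\sigma|\ge\omega_{R_-}/2$.

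We measure such a term by $\mu_{R_-}[\,\cdot\,]_0+[\,\cdot\,]_1$ if $0<R<J$,
and by the norm $|\cdot|_*$ of its source if $R=0$. To $Y_J$ we assign the
size $\Gamma=\theta_{J_-}^2/\mu_{J_-}$. A step from $R$ to $R-p$ multiplies
the size by
\begin{equation}\label{step}
\lesssim M_p/\theta_{R_-} .
\end{equation}
If $R<J$, or if $J$ is odd, this is Step 1 of Lemma \ref{tree}. The second
bound in \eqref{resest} is needed there only when $R-p$ is odd, hence never
for the last step. If $R=J$ is even, then $[Y_J]_0\lesssim1$ and
$\Gamma/\theta_{J_-}\ge\frac12$, which gives \eqref{step} for $p\ge2$. For
$p=1$ we discard the harmonic pair as before, and the rest is
$\lesssim1/\mu_0$.

Let $m$ be the number of carries in $(R-p)+p$. By Lemma \ref{tree} and
\eqref{carry}, the factor \eqref{step} is at most
\[
K^{Cr}\,\frac{\eta(R)}{\eta(R-p)}\,\varrho^{-2m+R_--p_+},\qquad \eta(0)=1 .
\]
Call the step \emph{regular} if $p=2^{R_-}$. The exponent of $\varrho$ is $0$
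for a regular step and at most $-1$ for any other step.

A regular step deletes one binary digit. So a path with $i$ irregular steps
has at most $(i+1)(r+2)$ steps, and there are at most $K$ choices for each.
Put $\Sigma=\Gamma\eta(J)$. The paths with $i\ge1$ together contribute at most
\[
\Sigma\sum_{i\ge1}K^{Cr^2(i+1)}\varrho^{-i}\le\varrho^{-1/2}\Sigma .
\]

Exactly one path is regular. It meets the $\Psi_{2^n}$, $n\in D(J)$, in
increasing order of $n$, and we replace each of them by $\Psi_{2^n}^*$. The
main part of the wave that meets $\Psi^*_{2^n}$ has frequency near $-\omega_n$.
Its interaction with the term $e^{i\omega_nt}$ of $F_n$ is given by Lemmas
\ref{resolvent} and \ref{pairs}. Up to factors $K^{\pm C}$, the first step
produces the strength $\Gamma\eta_n$, and each later step multiplies the
strength by $\eta_n$.

The other terms of $F_n$ give frequencies near $-2\omega_n$. At an intermediate
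step they lose a factor $\lesssim1/\varrho$ in $[\,\cdot\,]_0$, which is the
only norm used by the later steps. At the last step they have zero average in
$\phi$.

Hence the averaged source of $Y_0$ is $G^1+G^2$, where, for all $t$,
\[
\int_0^1G^1=\gamma\chi(t)^j,\qquad |\gamma|\ge K^{-Cr}\Sigma,\qquad
\int_0^1\big(y|G^1|+|G^2|\big)\le\varrho^{-1/2+o(1)}\Sigma .
\]
We insert this in \eqref{moment} and use Lemma \ref{eig}. Since
$\tau\lambda_{j,l}\le1$, we have
$\int_{-\infty}^\tau e^{-\lambda_{j,l}(\tau-t)}\chi^j\,dt\ge K^{-10}$. Therefore
$|\langle E_j,\Phi_{j,l}\rangle|\ge K^{-Cr}\Sigma$. Finally
$\eta_{n+1}\ge\eta_n^2$, so $\Sigma\ge\frac12\theta_0^{-2J}\ge e^{-CK\log^5K}$.

For $j=1$ the bound follows from \eqref{moment} with $G=0$ and
$\Psi(0,t)=\chi(t)$. For $j=0$, averaging in $\phi$ leaves two equal terms,
each the interaction of $\chi e^{i\omega_0t}$ with its conjugate. We use the
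last assertion of Lemma \ref{pairs}, and test $\partial_tu-u''=G'$ with
$\sin l\pi y$. The coefficient has modulus at least $K^{-C}/\mu_0$.
\end{proof}

\section{Null controllability}\label{sec3}

\begin{theorem}\label{main}
Let $\nu,L,T>0$. For every $U_0\in\V^0$ there are real functions
$a_1,a_2\in C_c^\infty(0,T)$ such that the solution of \eqref{NS} with the
control \eqref{two} satisfies $U(T)=0$. For each $m$, the controls can be
chosen to tend to zero in $C^m$ as $\|U_0\|_2\to0$.
\end{theorem}

The theorem follows from the next two propositions.

\begin{proposition}\label{local}
Let $K$ be large and $\|U_0\|\le\varepsilon=\exp(-K^{3/2})$. There are a time
$T_K\le CK^{-1/4}$ and a control $f\in C_c^\infty(0,T_K)$ such that
\[
\|U(T_K)\|\le\varepsilon^{3/2},\qquad
\|f\|_{C^m}\le C_m\exp(-\tfrac12K^{1/8})\quad\text{for all }m .
\]
\end{proposition}

\begin{proposition}\label{global}
For every $U_0\in\V^0$ and $T>0$, the infimum of $\|U(T)\|_2$ over
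$f\in C_c^\infty(0,T)$ is zero.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Put $K_{n+1}=\lceil5K_n/4\rceil$. For large $K_0$ we have
$K_{n+1}^{3/2}\le\frac32K_n^{3/2}$ and $\sum T_{K_n}<T/2$. Proposition
\ref{global} on $(0,T/4)$, followed by free evolution, gives
$\|U(T/2)\|\le\exp(-K_0^{3/2})$. For small $U_0$, free evolution alone does
this.

Now apply Proposition \ref{local} with $K_0,K_1,\dots$ on consecutive
intervals. They accumulate at a time $T^*<T$. All derivatives of the control
tend to zero at $T^*$, so its extension by zero is smooth. By continuity
$U(T^*)=0$, and the fluid then stays at rest. The last assertion follows by
taking $K_0$ large.
\end{proof}

\begin{remark}
Neither input in \eqref{two} can be dropped. Suppose that
$\psi=a(t)\cos\kappa(x-x_0)$, with $a\in C_c^\infty(0,T)$, steers $U_0$ to
rest. The mirror image of the solution about $x=x_0$ has the same control and
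the same final state. By backward uniqueness \cite{BT}, $U_0$ must be
symmetric. We make no claim about other single profiles, about localized
profiles, or about targets other than rest.
\end{remark}

\subsection{Small data}
We keep the notation of Section \ref{osc}, with the original compactly
supported $\chi$. Put $\alpha_0=\exp(-K^{1/8})$, and let $\mathcal B$ be the
closed ball of radius $\alpha_0^{1/2}$ in $X$. Throughout, $U\in\mathcal B$ and
$|z|\le\alpha_0$. We first show that the average over $\phi$ costs almost
nothing.

\begin{lemma}\label{average}
$\|\cP_0(U,z)-\cG(U,z)\|\le e^{-K^3}$.
\end{lemma}

\begin{proof}
For complex $\xi$ with $|\xi|<K^{-9}$, define a state $Y(\xi)$ in three stages.
Start from $U$ and evolve freely for the time $\tau/4-\xi$. Then apply the
control $\vartheta(t/\tau)\chi_0(t-\xi)F(t)$ for $\tau/4\le t\le3\tau/4$, with
the same envelope in $\tilde f$. Then evolve freely for the time $\tau/4+\xi$.

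By Lemma \ref{flow}, $Y$ is holomorphic and bounded by $C$. For real $\xi$, a
shift of time shows that $\|Y(\xi)-\cP_\xi(U,z)\|\le e^{-cK^4}$, because the
two controls differ only in the position of the cutoff.

Let $p=2\pi/\varpi$ and
$\mathcal Dy(\xi)=y(\xi)-p^{-1}\int_0^py(\xi+s)\,ds$. Take $m=K^3$.
Periodicity gives $\mathcal D^m\cP|_{\xi=0}=\cP_0-\cG$. Cauchy's estimates give
\[
\|\mathcal D^mY(0)\|\le p^m\sup_{[0,mp]}\|Y^{(m)}\|\le C(4\pi/K)^m .
\]
These two vectors differ by at most $2^me^{-cK^4}$.
\end{proof}

The \emph{class $j$} is the sum of the modes congruent to $j$ modulo $N$. Let
$\mathcal T$ be the translation by $L/N$, which multiplies class $j$ by
$e^{2\pi ij/N}$. It multiplies $f$ by $e^{2\pi i/N}$. By the congruences for
the frequencies, a shift of $\phi$ by $2\pi/(N\varpi)$ gives
\begin{equation}\label{sym}
\mathcal T\cG(U,\alpha,(s_j))=\cG(\mathcal TU,\alpha,(e^{2\pi ij/N}s_j)).
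\end{equation}

Let $(\cR U)(x,y)=(-u,v)(-x,y)$. This reflection maps solutions to solutions
and preserves the form \eqref{two} of the control. Consequently, if
$U_{n+1}=\cR\cP_0(U_n,z_n)$, then $\cR^nU_n$ is the state at time $n\tau$ of a
controlled solution: every second control is reflected. We therefore study
$\cF=\cR\cG$.

Cauchy's estimates give
\begin{equation}\label{close}
\|D_U\cF-\cR S(\tau)\|\le C\alpha_0^{1/2},\qquad
\|\cF(0,z)\|\le C\omega_0^2\alpha_0 .
\end{equation}
So $\cF(\cdot,z)$ has Lipschitz constant at most $1-c\tau$ and maps
$\mathcal B$ into $(1-c\tau/2)\mathcal B$. Let $U_\alpha$ be the fixed point of
$\cF(\cdot,\alpha,0)$. It is holomorphic in $\alpha$, vanishes at $\alpha=0$,
and lies in class $0$ by \eqref{sym}.

The reflection reverses the mean flow at each step. This is what allows us to
travel between $0$ and $U_\alpha$ in a short time.

\begin{lemma}\label{ramp}
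Let $0<\alpha<\alpha_0$, and let $(U^-,U^+)$ be $(0,U_\alpha)$ or
$(U_\alpha,0)$. There are numbers $\beta_n\in[0,\alpha]$, $-K^6\le n<K^6$, such
that every orbit $V_{n+1}=\cF(V_n,\beta_n,0)$ in $\mathcal B$ satisfies
\[
\|V_{K^6}-U^+\|\le\|V_{-K^6}-U^-\|+e^{-K^2}.
\]
\end{lemma}

\begin{proof}
Put $\beta(\xi)=\alpha/(1+e^{\mp\xi/K^3})$, with the upper sign in the first
case, and let $\beta_n=\beta(n)$. On the strip $|\im\xi|<K^3$ we have
$|\beta|\le\alpha$. By contraction there is a holomorphic function $Y$ on the
strip, with values in the class $0$ part of $\mathcal B$, such that
$Y(\xi+1)=\cF(Y(\xi),\beta(\xi),0)$.

On class $0$, the operator $1-\cR S(\tau)$ has an inverse of norm at most $2$.
Indeed it equals $1+S(\tau)$ on mode $0$, and $\|S(\tau)\|\le e^{-cK}$ on the
other modes of this class. By \eqref{close}, on the disc $|\xi\mp K^6|<K^3$,
\[
\|Y(\xi)-U^\pm\|\le C\|Y(\xi+1)-Y(\xi)\|+Ce^{-K^3}.
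\]
Let $m(R)$ be the supremum of the left side on the concentric disc of radius
$R$. Cauchy's estimate gives $m(R-C')\le\frac12m(R)+Ce^{-K^3}$ for a fixed
$C'$. Iterating, we get $\|Y(\pm K^6)-U^\pm\|\le Ce^{-cK^3}$. The lemma follows
because $\|V_n-Y(n)\|$ does not increase.
\end{proof}

Consider the double step
$\cF_2(U,s)=\cF(\cF(U,\alpha,s),\alpha,0)$, and write its linearization at
$(U_\alpha,0)$ as
\[
(V,s)\mapsto\cM V+\sum_{|j|\le K}s_jB_j .
\]

\begin{lemma}\label{linear}
There is $\alpha\in(0,\alpha_0/2)$ with the following property. For every real
$V_0\in X$ there are admissible inputs $s^{(n)}$, zero for $n\ge K$, such that
$|s^{(n)}|\le e^{K^{5/4}}\|V_0\|$ and the linearized orbit satisfies
\[
\|V_{K+n}\|\le\exp(2K^{5/4}-cn\tau K^2)\,\|V_0\|\qquad(n\ge0).
\]
\end{lemma}

\begin{proof}
By \eqref{sym}, $\cM$ preserves the classes and $B_j$ lies in class $j$. By
\eqref{close}, $\|\cM\|\le1$ and $\|\cM-S(2\tau)\|\le C\alpha_0^{1/2}$.

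Let $|j|\le K$ and $l\le K$. The operator $S(2\tau)$ is self-adjoint. By Lemma
\ref{eig}, its eigenvalue $e^{-2\tau\lambda_{j,l}}$ is simple in class $j$ and
lies at distance at least $c\tau$ from the rest of the spectrum in that class.
Hence $\cM$ has nearby simple eigenvalues $\rho_{j,l}$. Their Riesz projections
$\Pi_{j,l}$ are holomorphic in $\alpha$ and lie within $K^C\alpha_0^{1/2}$ of
the unperturbed ones. If $\Pi$ is the sum of all these projections, then
\begin{equation}\label{high}
\|\cM(1-\Pi)\|\le e^{-c\tau K^2}.
\end{equation}

Let $0\le j\le K$ and let $U$ be any element of class $0$. The coefficient of
$\alpha^p$ in $\partial_{s_j}\cG(U,\alpha,0)$ has degree $p+1$ in
$(f,\tilde f)$. So it involves only the classes $p+1,p-1,\dots,-p-1$. It also
lies in class $j$, and therefore it vanishes for $p<p_j$. It follows that
\[
b_{j,l}(\alpha):=\langle\Pi_{j,l}B_j,\Phi_{j,l}\rangle
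=\alpha^{p_j}e^{-\tau\lambda_{j,l}}\langle E_j,\Phi_{j,l}\rangle\,
Q_{j,l}(\alpha),
\]
where $Q_{j,l}$ is holomorphic and $Q_{j,l}(0)=1$. We have
$|b_{j,l}|\le\omega_0^C$. Proposition \ref{key} and the maximum principle give
$|Q_{j,l}|\le\exp(2K^{9/8})$ for $|\alpha|\le\alpha_0$.

We use Cartan's estimate \cite[Lecture 11]{Lev}: if $Q$ is holomorphic for
$|\alpha|\le2eR$, with $Q(0)=1$ and $|Q|\le e^H$, and if $0<\delta<1$, then
$\log|Q|\ge-H\log(C/\delta)$ for $|\alpha|\le R$, outside discs whose radii
sum to at most $\delta R$. Take $\delta=K^{-3}$ and $R=\alpha_0/2e$. The
exceptional discs of the $K(K+1)$ functions do not cover $(0,R)$. Hence for
some $\alpha\in(0,R)$, with $\alpha\ge R/2$ if $K$ is large,
\[
\|\Pi_{j,l}B_j\|\ge\exp(-CK^{9/8}\log K)\qquad\text{for all }j,l .
\]

For each $j\ge0$, the conditions $\Pi_{j,l}V_K=0$ read
\[
\Big(\sum_{n=0}^{K-1}\rho_{j,l}^{K-1-n}s_j^{(n)}\Big)\Pi_{j,l}B_j
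=-\rho_{j,l}^K\Pi_{j,l}V_0,\qquad 1\le l\le K .
\]
This is a Vandermonde system whose nodes lie in the unit disc and are $c\tau$
apart. By Lagrange's formula its inverse has norm at most $K^{CK}$, which gives
the bound on $s^{(n)}$. The solution is real for $j=0$, and the classes $-j$
are handled by conjugation. Thus $\Pi V_K=0$, and \eqref{high} finishes the
proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Take $\alpha$ from Lemma \ref{linear}. We first follow the map $\cF$. Lemma
\ref{ramp} brings the initial state to $U_\alpha+V_0$ with
$\|V_0\|\le2\varepsilon$.

Next make $K+\lceil K^{27/4}\rceil$ double steps with the inputs of Lemma
\ref{linear}. The map $\cF_2$ is $1$-Lipschitz in $U$ and
$\omega_0^C$-Lipschitz in $s$, so the distance to $U_\alpha$ stays below
$\varepsilon e^{2K^{5/4}}$. Each step differs from its linearization by at most
$\omega_0^C\varepsilon^2e^{4K^{5/4}}$. The final distance to $U_\alpha$ is
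therefore at most
\[
\varepsilon^2e^{5K^{5/4}}+2\varepsilon e^{2K^{5/4}-cK^{7/4}}
\le\varepsilon^{7/4}.
\]
Lemma \ref{ramp} then leads to a state of norm at most
$\varepsilon^{7/4}+e^{-K^2}$.

In all we have made at most $CK^{27/4}$ steps, which take a time at most
$CK^{-1/4}$. By Lemma \ref{average} and the contraction property, the orbit of
$\cR\cP_0$ with the same parameters stays in $\mathcal B$ and differs by at most
$K^7e^{-K^3}$. Finally, each control \eqref{burst} is supported inside its step
and has $C^m$ norm at most $C_m\omega_0^{m+1}\alpha_0$.
\end{proof}

\subsection{Large data}
The parameters of Section \ref{osc} play no further role. Put
$\zeta=h_\kappa h_\kappa'$, so that
$\zeta'=\kappa^2\cosh(2\kappa(1-y))/\sinh^2\kappa$ is strictly monotone. Up to
a gradient, $(U\cdot\nabla)U=-w\nabla\Psi$. We consider the extended system
\begin{equation}\label{ext}
\partial_tU-\Delta U=w\nabla\big(\Psi+g(t)\zeta\big)+\nabla p,\qquad
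u|_{y=0}=b_0,\quad u|_{y=1}=b_1,
\end{equation}
with the normal velocity given by $f$ as before.

An \emph{extended control} is a quadruple $(f,b_0,b_1,g)$. Here
$f,g\in C_c^\infty(0,T)$, and $b_0,b_1$ are trigonometric polynomials in
$\kappa x$ with coefficients in $C_c^\infty(0,T)$. The entries $b_0,b_1,g$ are
real. Up to a gradient, $w\nabla\zeta=-\zeta'\partial_xU-(0,\zeta''u)$. So
\eqref{ext} has the usual energy estimate and a unique weak solution.

Let $\omega\to\infty$, $\iota=e^{i\pi/4}$ and $\mu=\iota\sqrt\omega$. For a
trigonometric polynomial $m$, let $\mathcal H_im$ be its harmonic extension from
the wall $y=i$ that is constant on the other wall and has an $x$-average
independent of $y$. Put
\[
\mathcal L_im=m\,e^{-\mu|y-i|}\vartheta_i(y)-\mathcal H_im,
\]
where $\vartheta_i$ is a cutoff equal to $1$ near the wall $y=i$ and supported
within distance $1/3$ of it. The field $\nabla^\perp\mathcal L_im$ is tangent
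to both walls.

Let $a,m_0,m_1$ be complex trigonometric polynomials with coefficients in
$C_c^\infty(0,T)$, where $a$ contains only the modes $\pm1$. The $m_i$ may
depend on $\omega$, provided they converge in $C^\infty$, with bounded degree
and with supports in a fixed compact set. In \eqref{incA} and \eqref{incB}
they stand for their limits. We use two kinds of oscillation.

\smallskip\noindent
(A) Take $\cW=\omega^{1/4}\mathcal H_0a
+\omega^{-1/4}(\mathcal L_0m_0+\mathcal L_1m_1)$, and put
\begin{equation}\label{incA}
\delta b_0=2\re(m_0\bar a_x),\qquad \delta b_1=\delta g=0 .
\end{equation}
(B) Take $\cW=\omega^{1/2}\mathcal H_0a+\mathcal L_1m_1$ with
$|m_1|\le\frac1{100}$. With $n=\bar\iota\kappa a/\sinh\kappa$, put
\begin{equation}\label{incB}
\begin{gathered}
\delta b_0=0,\qquad \delta g=-2\im(\bar aa_x),\\
\delta b_1=4\im(m_1\bar n_x)+2\partial_x\im(m_1\bar n)
-\im(m_1\partial_x\bar m_1)-\tfrac32\partial_x|m_1|^2 .
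\end{gathered}
\end{equation}
Note that $\delta g$ does not depend on $x$.

\begin{lemma}\label{relax}
Fix $U_0$ and an extended control, and add to its boundary data the trace of
$\nabla^\perp2\re(e^{i\omega t}\cW)$. As $\omega\to\infty$, the state $U(T)$
converges in $L^2$ to the final state for the extended control
$(f,b_0+\delta b_0,b_1+\delta b_1,g+\delta g)$.
\end{lemma}

\begin{proof}
\emph{Step 1: an approximate solution.} Write
$\nabla^\perp2\re(e^{i\omega t}\cW)=U^p+U^b$, where $U^b$ comes from the terms
with $e^{-\mu|y-i|}$. Then $U^p=\nabla^\perp\Psi^p$ with
$\Psi^p=2\sqrt\omega\re(e^{i\omega t}q)$ and $q$ harmonic. We have $q\to0$ in
case (A) and $q\to ah_\kappa$ in case (B). The fields $\partial_tU^p$ and
$(U^p\cdot\nabla)U^p$ are gradients of periodic functions, and $\Delta U^p=0$.

Let $Y=\sqrt\omega\,d$. Consider the terms of $-(U\cdot\nabla)U$, for
$U=U^p+U^b$, that contain $U^b$. They are $O(\omega^{1/2}e^{-cY})$, except for a
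tangential force
\[
\omega\sum_{j=0,\pm2}e^{ij\omega t}H_j(t,x,Y)
\]
at one wall, with exponentially decaying profiles $H_j$. In case (A) this wall
is $y=0$, and $H_0=2\re(i\bar a_xm_0e^{-\iota Y})$. In case (B) it is $y=1$, and
\[
H_0=2\re(\bar Z_xZ_{YY})-\partial_x\big(|Z_Y|^2-|n|^2\big),\qquad
Z=\iota nY+m_1(e^{-\iota Y}-1).
\]
In both cases, direct integration shows that $\int_0^\infty YH_0\,dY$ is given
by the formula for $\delta b_i$ at that wall.

Let $Q_j$ be the decaying solutions of $(ij-\partial_Y^2)Q_j=H_j$ with
$Q_{\pm2}(0)=0$. Then $Q_0(0)=-\int_0^\infty YH_0\,dY$. At the same wall $y=i$,
put
\[
U^c=\nabla^\perp\Big(\vartheta_i\int_i^y\sum_je^{ij\omega t}Q_j\,dy\Big).
\]
Let $U^d$ be a smooth divergence-free lifting of the original boundary data
minus the trace of $U^c$, with compact support in time. We choose it to
converge in $C^\infty$ to a lifting of the limiting data. Then
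$U^a=U^p+U^b+U^c+U^d$ has the required boundary values, and $R=U-U^a$ vanishes
on the walls.

Modulo gradients, the residual of $U^a$ in \eqref{ext} is
\begin{equation}\label{resid}
\cE_0+\sqrt\omega\sum_{1\le|j|\le2}e^{ij\omega t}\cE_j,\qquad
|\cE_0|\le C(1+\omega^{3/4}e^{-cY}),\quad \|\cE_j\|_{C^1_tL^2}\le C .
\end{equation}
Indeed, $U^c$ cancels the terms of size $\omega$. The largest remaining layer
terms are $v^p\partial_yu^c$ and $v^d\partial_yu^b$. They have size
$\omega^{3/4}$ in case (A). In case (B) they have size $\omega^{1/2}$, since
$v^p=O(1+Y)$ and $v^d=O(d)$ near $y=1$. The unbounded terms outside the layers
come from $\partial_tU^c$ and from the terms linear in $U^p$, and they
oscillate as stated. By Hardy's inequality $\|R/d\|_2\le2\|\nabla R\|_2$, the
term $\cE_0$ is bounded in $H^{-1}$.

\emph{Step 2: a uniform energy bound.} We have
$|U^a|+d|\nabla U^a|\le C\sqrt\omega$, and
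$d^2|\nabla(U^b+U^c)|\le\frac1{32}$ for large $\omega$. By Hardy's inequality
and \eqref{resid},
\[
\frac d{dt}\|R\|_2^2+\frac32\|\nabla R\|_2^2\le C(1+\|R\|_2^2)
+\sqrt\omega\sum_{1\le|j|\le2}e^{ij\omega t}\mathcal Q_j(t,R).
\]
Here $\mathcal Q_j=\int(\mathcal S_jR-2\cE_j)\cdot R$. The matrices
$\mathcal S_j$ come from $\nabla U^p$ and are bounded in $C_t^1L^\infty$.

Let $\Pi_\omega$ be the spectral projection of $A$ on $[0,\omega]$. Since
$\sqrt\omega\|R-\Pi_\omega R\|_2\le\|\nabla R\|_2$, replacing $R$ by
$\Pi_\omega R$ in the sum costs at most $C(1+\|R\|_2)\|\nabla R\|_2$. Put
\[
\mathcal N=1+\|R\|_2^2-\sum_j\frac{e^{ij\omega t}}{ij\sqrt\omega}
\mathcal Q_j(t,\Pi_\omega R),
\]
which is comparable to $1+\|R\|_2^2$. In $\mathcal N'$ the terms of size
$\sqrt\omega$ cancel. The new terms are $O(\mathcal N)$ and
$\langle\partial_tR,\Xi\rangle$, where $\Xi$ lies in the range of $\Pi_\omega$
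and $\sqrt\omega\|\Xi\|_2+\|\nabla\Xi\|_2\le C\mathcal N^{1/2}$. The equation
for $R$, with the inequalities of Hardy and Ladyzhenskaya, gives
\[
|\langle\partial_tR,\Xi\rangle|\le C\mathcal N^{1/2}(1+\|\nabla R\|_2)
+C\omega^{-1/4}\mathcal N^{3/4}\|\nabla R\|_2^{3/2}.
\]
Hence $\mathcal N'+\|\nabla R\|_2^2\le C\mathcal N+C\mathcal N^3/\omega$. For
large $\omega$, this bounds $R$ in $L^\infty(0,T;\V^0)\cap L^2(0,T;\V^1)$.

\emph{Step 3: the limit.} Let $\Phi\in C_c^\infty(\Omega)^2$ be divergence
free. On its support, $U^b$ and $U^c$ tend to zero and $w$ is bounded in
$L^2_{t,x,y}$. When tested with $\Phi$, the field $U-U^p$ satisfies \eqref{ext}
with the additional term $\int w\,\nabla\Psi^p\cdot\Phi$.

For smooth $\varphi$ with the same support, the vorticity equation gives
\[
\int_0^t\!\!\int w\,(\partial_t\varphi+U^p\cdot\nabla\varphi)
=O\big(\sup_t\|\varphi\|_{C^3}\big).
\]
Take $\varphi=2\omega^{-1/2}\re(-ie^{i\omega t}\nabla q\cdot\Phi)$. Then
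$\partial_t\varphi=\nabla\Psi^p\cdot\Phi+O(\omega^{-1/2})$. Moreover,
$U^p\varphi$ equals $2\im(q_x\bar q_y)\Phi$ plus terms with the factors
$e^{\pm2i\omega t}$. The latter contribute $O(\omega^{-1/2})$, by the same
identity with test functions of size $1/\omega$. Therefore, uniformly in $t$,
\[
\int_0^t\!\!\int w\,\nabla\Psi^p\cdot\Phi
=\int_0^t\!\!\int w\,\nabla\big(-2\im(q_x\bar q_y)\big)\cdot\Phi
+O(\omega^{-1/2}),
\]
and $-2\im(q_x\bar q_y)\to\delta g\,\zeta$.

In particular, $\langle R(t),\Phi\rangle$ is equicontinuous up to $o(1)$. The
fields $\Phi$ are dense in $\V^0$ and in $\V^1$. Along a subsequence, $R(t)$
therefore converges weakly for each $t$, and $R$ converges strongly in
$L^2(0,T;\V^0)$. The limit of $U^d+R$ is the unique weak solution for the
limiting control. All controls vanish on a fixed interval before $T$, so the
convergence at time $T$ is strong.
\end{proof}

\begin{lemma}\label{saturate}
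Every final state of \eqref{ext} lies in the $L^2$ closure of the final states
obtained from the same $U_0$ with $b_0=b_1=g=0$.
\end{lemma}

\begin{proof}
Call an extended control \emph{good} if its final state lies in this closure.
Let $\mathcal C$ be a linear space of good controls that contains the traces of
an oscillation (A) or (B), and let $\delta$ be the corresponding increment. If
a coset of $\mathcal C$ is good, then its translate by $\delta$ is good, by
Lemma \ref{relax}. So all finite sums of such increments may be added to
$\mathcal C$. The increments are quadratic in $(a,m_0,m_1)$, so scaling and
repetition remove the smallness condition in (B).

Below, $\rho\in C_c^\infty(0,T)$ is real. Every real function in
$C_c^\infty(0,T)$ is a difference of two such squares $\rho^2$. We start from
$\mathcal C=\{(f,0,0,0)\}$ and enlarge it four times.

1. \emph{All $b_0$.} In (A), given a polynomial $m$, determine $m_0,m_1$ by
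$\cW_y=-\mu\omega^{-1/4}m$ at $y=0$ and $\cW_y=0$ at $y=1$. In each mode this
is a diagonally dominant system, and $m_0\to m+\bar\iota h_\kappa'(0)a$. The
choice $m=0$, $a=\rho e^{\pm i\kappa x}$ gives
$\delta b_0=\mp\sqrt2\,\kappa h_\kappa'(0)\rho^2$. This yields all $b_0$ of
degree $0$. If degree $j$ is available, take $m=m(t)e^{-ij\kappa x}$ and
$a=\rho e^{i\kappa x}$. The term $2\re(m\bar a_x)$ then yields degree $j+1$.

2. \emph{The modes $\pm2$ of $b_1$.} In (B), take $a=\rho\cos(\kappa x+\phi)$
and determine $m_1$ by $\cW_y=0$ at $y=1$. Then $m_1\to n$ and $\delta g=0$.
The increment $\delta b_1=-\frac32\partial_x|n|^2$ is a positive multiple of
$\rho^2\sin(2\kappa x+2\phi)$, with $\phi$ arbitrary.

3. \emph{The mode $0$ of $b_1$.} In (B), take $a=0$ and
$m_1=\rho e^{\pm2i\kappa x}$. Then $\delta b_1=\pm2\kappa\rho^2$ and
$\delta g=0$.

4. \emph{All $g$.} In (B), take $a=\rho e^{\pm i\kappa x}$ and $\cW_y=0$ at
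$y=1$. Then $\delta g=\mp2\kappa\rho^2$, and $\delta b_1$ is independent of
$x$, so it can be cancelled by item 3.

This proves the lemma for controls with $b_1=0$, which are the only ones used
below. The remaining $b_1$ are obtained as follows. Take
$a=\rho e^{i\kappa x}$, choose the mode $1$ of $m_1$ as in item 4, and add
$m(t)e^{-ij\kappa x}$ to $m_1$, where the modes $\pm j$ of $b_1$ are already
available. By \eqref{incB}, the part of $\delta b_1$ that depends on $x$ is
$\kappa\re\big[(3i(j+1)-j-5)\,m(t)e^{-ij\kappa x}\bar n\big]$. This yields the
modes $\pm(j+1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{global}]
By Lemma \ref{saturate} we may use \eqref{ext}. We take $f=b_1=0$. Evolve
freely up to the time $T/4$. Let $w_1\in L^2$ be the vorticity at that time,
and let $u_1(y)$ be the $x$-average of the first component.

On $(T/4,T/4+\epsilon)$ take $b_0=0$ and $g\ge0$ with $\int g=M$. The energy is
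bounded in terms of $M$, uniformly in $\epsilon$. Test the vorticity equation
with $\varphi(x-\zeta'(y)\int_{T/4}^tg,\,y)$, where
$\varphi\in C_c^\infty(\Omega)$. The drift cancels, and the other terms
contribute $O(\epsilon)$. The drift does not appear in the equation for the
mean flow. So, as $\epsilon\to0$, the state $U(T/4+\epsilon)$ converges weakly
to the field $U^M\in\V^0$ with mean flow $u_1$ and vorticity
$w_1(x-M\zeta'(y),y)$.

The fields $U^M$ are bounded in $H^1$. Since $\zeta''\ne0$ on $(0,1)$, the
Riemann--Lebesgue lemma shows that their nonzero modes tend weakly to zero as
$M\to\infty$. Hence $U^M\to(u_1,0)$ in $L^2$.

From the state $(u_1,0)$, with $g=0$ and $b_0=b_0(t)$, system \eqref{ext} is
the heat equation on $(0,1)$ with a Dirichlet control at $y=0$. This equation
is approximately controllable, so some $b_0\in C_c^\infty(T/2,T)$ makes its
final state as small as we wish. Fix this $b_0$, then take $M$ large, and
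finally take $\epsilon$ small. Continuity of the flow completes the proof.
\end{proof}

\end{document}
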